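# The limiting spectral distribution and invertibility of random Toeplitz matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $T_n$ be the non-symmetric $n\times n$ Toeplitz matrix whose diagonals are i.i.d. with mean $0$ and variance $1$. We prove that the eigenvalue distribution of $T_n/\sqrt n$ converges to a universal law on $\mathbb C$. No density or higher moment is assumed, so random signs are included. The main step is that the least singular value of $T_n/\sqrt n-z$ exceeds $\exp(-n^{\varepsilon})$ with probability tending to one. We also prove that random Toeplitz, symmetric Toeplitz and Hankel matrices are invertible with probability tending to one, for every non-constant entry distribution.

## 1. Introduction

Let $(\xi_j)_{j\in\mathbb Z}$ be independent copies of a real or complex random variable $\xi$, and put
$$T_n=(\xi_{i-j})_{0\le i,j<n},\qquad T_n^{\rm sym}=(\xi_{|i-j|})_{0\le i,j<n}.$$

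### Previous results

Bai [2] asked for the limiting spectral distributions of Toeplitz and related patterned matrices. Bryc, Dembo and Jiang [8] and Hammond and Miller [11] solved the symmetric case by the method of moments. Massey, Miller and Sinsheimer [15] showed that the limit becomes Gaussian if the first row is a palindrome. For circulants, symmetric or not, explicit eigenvalue formulas give the limit [6, 16].

For $T_n$ there is no eigenvalue formula, and moments do not control the spectrum. The $*$-moments of $T_n/\sqrt n$ are known to converge; see Bose and Vishwakarma [7]. To my knowledge, convergence of the eigenvalue distribution, which is the Toeplitz analogue of the circular law [23], was open even for Gaussian $\xi$.

The obstacle is the least singular value. There are estimates for circulant [3], Gaussian Toeplitz [18, 19] and banded Toeplitz matrices [14]. For discrete entries even invertibility is a problem. Invertibility with high probability is due to Komlós [13] for i.i.d. matrices and to Costello, Tao and Vu [9] for symmetric matrices. For circulants see [16, 17]. For Toeplitz matrices with uniform $0/1$ entries, Daykin's count over $\mathbb F_2$ [10] gives invertibility with probability at least $1/2$. I know of no earlier proof that this probability tends to one.

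### New results

**Theorem 1.** There is a probability measure $\mu_T$ on $\mathbb C$ such that, whenever $\mathbb E\xi=0$ and $\mathbb E|\xi|^2=1$, the empirical eigenvalue distribution of $T_n/\sqrt n$ converges weakly in probability to $\mu_T$. The measure $\mu_T$ is rotation invariant, has unbounded support, and satisfies $\int|w|^{2k}d\mu_T\le k!$. It is determined by
$$\int\log|w-z|\,d\mu_T(w)=\int\log s\,d\nu_z(s)\quad\text{for a.e. }z,\tag{1}$$
where $\nu_z$ is the limiting singular value distribution of $T_n/\sqrt n-z$.

Thus $\mu_T$ is the Brown measure of the $*$-limit.

**Theorem 2.** Let $\xi$ be non-constant with a finite moment of some positive order. Let $M_n$ be deterministic Toeplitz matrices with $\|M_n\|\le n^{O(1)}$. Then for every $\varepsilon>0$,
$$\mathbb P\big(s_{\min}(T_n+M_n)\le e^{-n^\varepsilon}\big)\to0.$$

**Theorem 3.** For every non-constant $\xi$, the matrices $T_n$ and $T_n^{\rm sym}$ are invertible with probability tending to one.

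Reversing the columns turns $T_n$ into a Hankel matrix, so Theorems 2 and 3 also cover Hankel matrices. The proofs give no rate for these probabilities.

### Method

We regard $\det(H+B)$, for $H$ Hankel, as a polynomial in a corner perturbation $B$, and record only the algebraic relations among its coefficients. These records form a compact space on which resampling the entries of $H$ acts. Section 3 proves a rigidity theorem for stationary measures on this space. It borrows the shearing argument of Ratner [20] and the drift argument of Benoist and Quint [4], which Simmons and Weiss [22] applied to continued fractions on fractals.

To pass from invertibility to singular values, Section 5 treats nearly square matrices using the central index of Wiman–Valiron theory [12]. Section 7 counts small singular values by averaging over one Fourier mode, an idea Sen and Virág [21] used in the symmetric Gaussian case.

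## 2. Reduction to random bits

We use a Bernoulli decomposition as in [1]. Let $Y$ be whichever of $\operatorname{Re}\xi$, $\operatorname{Im}\xi$ is non-constant. Choose a non-atom $y$ with $p=\mathbb P(Y>y)\in(0,1)$. Let $\xi^0,\xi^1$ have the laws of $\xi$ given $Y<y$ and given $Y>y$, with corresponding parts $Y^0,Y^1$.

For small $d>0$, the events $Y^0<y-d$ and $Y^1>y+d$ each have probability at least $1/2$. Couple $\xi^0,\xi^1$ so that one of these events always occurs. Then $|\xi^1-\xi^0|\ge d$, and $\xi$ has the law of $\xi^0+b(\xi^1-\xi^0)$, where $b$ is an independent Bernoulli($p$) variable.

Condition on an i.i.d. sequence of such pairs. By dominated convergence, the statements about $T_n$ in Theorems 2 and 3 reduce to the same statements about
$$H=(h_{i+j})_{0\le i,j<n},\qquad h_j=x_{j,n}+d_jb_j.\tag{2}$$
Here the $b_j$ are i.i.d. Bernoulli($p$), the numbers $x_{j,n},d_j$ are deterministic, and $|d_j|\ge d$. In Theorem 2, Borel–Cantelli lets us also assume that for large $n$
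$$|x_{j,n}|+|d_j|\le n^{C_0}\qquad(0\le j\le2n-2).\tag{3}$$
Put $p_*=\min(p,1-p)$ and $q=1-p_*$.

## 3. A rigidity theorem for Hankel determinants

### 3.1 States

Let $K$ be a field of characteristic zero. Let $\mathcal M_r$ be the space of $\mathbb N\times\mathbb N$ matrices over $K$ supported in $[0,r)^2$. Let $\mathcal U$ be the space of finitely supported Hankel matrices $u=(u_{i+j})$. We say $u$ has *order* $r$ if $u_{r-1}\ne0$ and $u_j=0$ for all $j\ge r$. We identify $u$ with $\sum_j u_jt^{-j-1}\in K((t))/K[[t]]$, so its order is the order of the pole.

Consider formal multi-affine functions
$$P(B)=\sum_{S\subset\mathbb N^2\text{ finite}}P_S\prod_{(i,j)\in S}B_{ij},\qquad P_S\in K.$$
The model is $c\det(H+B_{[n]})$, where $c\in\mathbb C$, $H$ is a complex $n\times n$ Hankel matrix, and $B_{[n]}$ is the upper left $n\times n$ corner of $B$.

Call $P$ a *state* if its coefficients satisfy every polynomial identity over $\mathbb Z$ that holds for all models of sufficiently large size. If $P$ is a state and $u\in\mathcal U$, then $P^u=P(\cdot+u)$ is a state. Indeed, expanding a translated identity in powers of the $u_j$ gives further identities.

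Let $\tau_k=\tau_k(P)$ be the coefficient of $B_{00}\cdots B_{k-1,k-1}$, so that $\tau_0=P(0)$. In the model, $\tau_k$ is $c$ times the minor obtained by deleting the first $k$ rows and columns. All states have the following properties, because these are polynomial identities in the model once denominators are cleared.

**(S1)** If $u$ has order at most $2k+1$, then $\tau_k(P^u)=\tau_k(P)+u_{2k}\tau_{k+1}(P)$.

**(S2)** On $\mathcal M_k$, the polynomial $P$ has degree at most $k$, and its part of degree $k$ is $\tau_k\det B_{[k]}$. If $\tau_k\ne0$, then $P(B)=\tau_k\det(\Sigma+B_{[k]})$ on $\mathcal M_k$. The matrix $\Sigma$ (a Schur complement) is unique, and its entries are, up to sign, ratios of coefficients of $P$.

**(S3)** If $\tau_0\ne0$, then $P(B)=\tau_0\det(1+BG)$ for a symmetric matrix $G$. The skew-symmetric matrix $C_{ij}=G_{i-1,j}-G_{i,j-1}$ has rank at most two. Entries with a negative index are zero.

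For (S3), take $G=H^{-1}$ in the model and let $Z$ be the lower shift. Then $C=G(HZ-Z^TH)G$, and $HZ-Z^TH$ is supported on the last row and column.

### 3.2 Types and stationary measures

Fix a countable field $F$ of characteristic zero, and elements $e_j\in\mathcal U$ over $F$ of order exactly $j+1$, for $j\ge0$.

Let $P$ be a state over some $K\supset F$, and let $v$ be a finite, possibly empty, tuple of parameters in $K$. Let $\mathcal R$ be the polynomial ring over $F$ with one variable for each $P_S$ and each coordinate of $v$. The *type* of $(P,v)$ is
$$\operatorname{tp}(P,v)=\{f\in\mathcal R:f(P,v)=0\}.$$
The types are exactly the prime ideals containing the identities of §3.1. They form a closed subset of the compact metrizable space $\{0,1\}^{\mathcal R}$.

Let $\mathcal X$ be the product of $\{0,1\}^{\mathbb N}$ with the space of types. The *flip* $\mathsf f_j$ changes the bit $b_j$, replaces $P$ by $P^{(1-2b_j)e_j}$, and fixes $v$. The flips are commuting continuous involutions of $\mathcal X$.

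Let $E_N$ be the Markov operator that uses flips to resample $b_0,\dots,b_{N-1}$ as independent Bernoulli($p$) variables. A probability measure on $\mathcal X$ is *stationary* if it is invariant under every $E_N$.

**Theorem 4.** Let $m$ be stationary, with no parameters, and suppose that
$$\lim_{L\to\infty}\ \sup_k\ m(\tau_k=\tau_{k+1}=\dots=\tau_{k+L}=0)=0.\tag{4}$$
Then $m(\tau_0=0)=0$.

The stationary measures form a compact convex set. Call its extreme points *ergodic*. A stationary measure is invariant under resampling any single bit, so
$$m(\mathsf f_jA)\ge p_*m(A),\qquad m(\tau_k\tau_{k+1}\ne0)\ge p_*m(\tau_{k+1}\ne0).\tag{5}$$
The second inequality follows from (S1) by resampling $b_{2k}$.

For stationary $m$, the operator $E_N$ is conditional expectation on the sets invariant under the first $N$ flips. If $m$ is ergodic, a set invariant under all flips has measure $0$ or $1$, since conditioning on it preserves stationarity. The reverse martingale theorem then gives
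$$E_N1_A\to m(A)\quad\text{a.s. and in }L^1.\tag{6}$$

Call an ergodic $m$ *nondegenerate* if $\limsup_km(\tau_k\ne0)>0$. In that case $m(\tau_0\tau_1\neq0)>0$ by (5). Also $\tau_k\ne0$ for infinitely many $k$ almost surely, because this event is flip-invariant by (S1) and has positive measure.

### 3.3 Shearing

The next lemma says that a suitable large translation turns two nearby states into approximate translates of each other.

**Lemma 5.** Let $k_0\ge1$ and $r\ge2k_0+20$. Let $P\ne P'$ be states over $K$ that agree on $\mathcal M_r$ and have $\tau_0\tau_1\ne0$. There are three distinct integers $N\ge r/2$ with the following property. For every $u\in\mathcal U$ of order $N$, there is $w\in\mathcal U$ of some order $k\in[k_0,k_0+7]$ such that
$$P'(u+B)=P(u+w+B)\qquad\text{for all }B\in\mathcal M_{N-k}.$$

*Proof.* Write $G(x,y)=\sum G_{ij}x^iy^j$, and use primes for objects attached to $P'$. We have $C_{01}=-\tau_1/\tau_0\ne0$. Since $C$ is skew-symmetric of rank two,
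$$C_{01}C_{ij}=C_{0i}C_{1j}-C_{1i}C_{0j}.$$
Writing $\wedge$ for the $2\times2$ determinant, we obtain
$$(x-y)G(x,y)=Q(x)\wedge Q(y),\qquad Q(t)=\Big(\sum_j\frac{C_{0j}}{C_{01}}t^j,\ \sum_jC_{1j}t^j\Big).$$
Here $Q(0)\ne0$ and $Q'\equiv Q\pmod{t^r}$. Choose $R\in K[[t]]^2$ with $R\wedge Q=1$. Then
$$Q'=A(Q+\phi R)$$
for scalar power series $A,\phi$. The orders of vanishing $a$ of $A-1$ and $f$ of $\phi$ are at least $r$. They are not both infinite, since $P\ne P'$.

Modulo $x-y$ we have $R(x)\wedge Q(y)\equiv1$ and $R(x)\wedge R(y)\equiv0$. Hence
$$G'(x,y)\equiv A(x)A(y)\Big(G(x,y)+\frac{\phi(x)-\phi(y)}{x-y}\Big)\pmod{(x^f,y^f)}.\tag{7}$$

The function $k(N)=\max(N-a,2N-f)$ is negative at $0$ and increases by $1$ or $2$ at each step. So four consecutive values of $N$ have $k(N)\in[k_0,k_0+7]$, and all are at least $r/2$. At least three of them satisfy $a\ne f-N$. Fix one, and put
$$s=N-k(N)=\min(a,f-N)\ge1.$$

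We now use $N\times N$ matrices, acting on $K[t]/(t^N)$. Equation (7) says that $G'=\mathsf A(G+\Phi)\mathsf A^T$, where $\mathsf A$ is multiplication by $A$ and $\Phi_{ij}=\phi_{i+j+1}$. For $B\in\mathcal M_s$ we have
$$\mathsf A^TB\mathsf A=B,\qquad B\Phi=\Phi B=0.$$
The matrix $\tilde u=\mathsf A^Tu\mathsf A$ is the Hankel matrix of $A^2u$. Comparing coefficients and using $f>N$ shows that $\Phi\tilde u$ is multiplication by $\phi A^2u\in tK[[t]]$. Therefore $\det(1+\tilde u\Phi)=1$, and
$$\psi:=(1+\tilde u\Phi)^{-1}\tilde u=\tilde u(1+\Phi\tilde u)^{-1}$$
is the Hankel matrix of $A^2u/(1+\phi A^2u)$. Now
$$1+(\tilde u+B)(G+\Phi)=(1+\tilde u\Phi)\big(1+(\psi+B)G\big).$$
Taking determinants gives $P'(u+B)=P(\psi+B)$. Finally,
$$w:=\psi-u=u\,\frac{A^2-1-\phi A^2u}{1+\phi A^2u}$$
has a pole of order $N-\min(a,f-N)=k(N)$, because $a\ne f-N$. ∎

### 3.4 Nearby states exist

**Lemma 6.** Let $m$ be nondegenerate, $m(\mathcal K)>0$, and $r\ge1$. Then $\mathcal K$ contains points $(b,\operatorname{tp}(P,v))$ and $(b',\operatorname{tp}(P',v))$ such that:

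- $P\ne P'$ are states over the same field that agree on $\mathcal M_r$;
- $b$ and $b'$ differ in at most two positions, both at least $r$.

*Proof.* Call the finite tuple consisting of $v$ and the coefficients of $P|_{\mathcal M_r}$ the *jet*. By Hilbert's basis theorem, jets have only countably many types. Shrink $\mathcal K$ so that the type of the jet is constant on it and $\tau_k\ne0$ infinitely often.

By (5), $\limsup_j\mathsf f_j\mathcal K$ has positive measure. So there are a point $\omega$ and an infinite set $J\subset[r,\infty)$ with $\mathsf f_j\omega\in\mathcal K$ for $j\in J$. Realize $\omega$ by $(P,v)$. Then $\mathsf f_j\omega$ is realized by $(P_j,v)$, where $P_j=P^{\pm e_j}$. All these tuples generate the same field $K$ over $F$. Let $D$ be its transcendence degree.

Suppose $D=\infty$, and fix $j\in J$. Some automorphism of $\overline K$ fixes $F$ and the jet of $(P_j,v)$ but moves a coefficient of $P_j$. Take $P_j$ and its image, with $b=b'$.

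Suppose $D<\infty$. We claim that the types of $(P_j,v)$, $j\in J$, are not all the same ideal $\mathfrak p$. Otherwise fix $j_0\in J$ and write $P_j=P_{j_0}^{u^{(j)}}$. The $u^{(j)}$ with $j\ne j_0$ are defined over $F$ and linearly independent, and translation by each preserves $\mathfrak p$.

Choose $2D+1$ of them and put $u=\sum z_ju^{(j)}$. Every element of $\mathfrak p$ vanishes at $(P_{j_0}^u,v)$ for all integers $z_j$. In characteristic zero it therefore vanishes when the $z_j$ are indeterminates. For indeterminates $z_j$, then, $P_{j_0}^u$ generates a field of transcendence degree at most $D$.

Apply (S2) with a large $k$ such that $\tau_k\ne0$. The Schur complements of $P_{j_0}^u$ and $P_{j_0}$ differ by $u$. So the $2D+1$ indeterminates lie in a field of transcendence degree at most $2D$. This contradiction proves the claim.

Take $j,j'\in J$ with different types. Their jets have the same type, so they generate isomorphic subfields. Embed the two realizations in one field so that the jets coincide. The resulting states differ because their types do. ∎

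### 3.5 Doubling

**Lemma 7.** Let $m$ be nondegenerate and $k_0\ge1$. There is an ergodic law of $(b,\operatorname{tp}(P,v,w))$, with a new parameter $w\in\mathcal U$ of order in $[k_0,k_0+7]$, under which both $(b,\operatorname{tp}(P,v))$ and $(b,\operatorname{tp}(P^w,v))$ have law $m$.

*Proof.* There are countably many clopen sets. By (6) and Egorov's theorem, there is a set $\mathcal K\subset\{\tau_0\tau_1\ne0\}$ of positive measure on which $E_N1_A\to m(A)$ uniformly, for each clopen $A$.

For large $r$, take points $\omega,\omega'\in\mathcal K$ from Lemma 6. One of the three integers $N$ in Lemma 5 has $b_{N-1}=b'_{N-1}$. Flipping this bit translates both states by the same $u=\pm e_{N-1}$. Take $w$ and $k$ from Lemma 5.

After this flip, resample simultaneously in both points all bits below $N-k$ at which $b$ and $b'$ agree. Let $m_r$ be the law of the resulting first point, with $w$ adjoined as a parameter. Let $\tilde m$ be a subsequential weak limit as $r\to\infty$. It is stationary, because $m_r$ is invariant under $E_{\min(r,N-k)}$.

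Our procedure resamples all but at most $k_0+9$ of the first $N$ bits. The laws of the two resulting points are therefore at most $p_*^{-k_0-9}E_N(\omega,\cdot)$ and $p_*^{-k_0-9}E_N(\omega',\cdot)$. By Lemma 5, the first resulting state translated by $w$ agrees with the second on $\mathcal M_{N-k}$. Their first $r$ bits also agree.

Testing on clopen sets, we find that both projections of $\tilde m$ in the statement are at most $p_*^{-k_0-9}m$. They are stationary, so they equal $m$ by extremality.

The condition on the order of $w$ is clopen. Hence the stationary measures satisfying it and having both projections equal to $m$ form a nonempty compact face of the set of stationary measures. Any extreme point of this face is the required law. ∎

### 3.6 Proof of Theorem 4

By Choquet's theorem, $m$ is a mixture of ergodic measures. A degenerate component gives $\{\tau_k=\dots=\tau_{k+L}=0\}$ probability tending to $1$ as $k\to\infty$, for every $L$. By (4) and Fatou's lemma, almost every component is nondegenerate. So assume that $m$ is nondegenerate, and suppose that $\delta=m(\tau_0=0)>0$.

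The event $\tau_k\ne0$ is invariant under the first $2k$ flips. By (6),
$$m(\tau_0=0,\ \tau_k\ne0)=\delta\,m(\tau_k\ne0)+o(1)\qquad(k\to\infty).$$
Using (5), we can choose $k_0\ge 1$ and $\delta'>0$ so that the left side is at least $\delta'$ for all $k\in[k_0,k_0+7]$.

Apply Lemma 7 successively $M$ times. We obtain an ergodic law with parameters $w_1,\dots,w_M$ such that
$$\big(b,\operatorname{tp}(P^{\sum\epsilon_iw_i})\big)\text{ has law }m\quad\text{for every }\epsilon\in\{0,1\}^M.$$
The orders of the $w_i$ are almost surely constant. So there are a set $I$ with $|I|\ge M/8$ and a number $k\in[k_0,k_0+7]$ such that $w_i$ has order $k$ for all $i\in I$. Translation by these $w_i$ preserves $\tau_k$. For independent uniform bits $\epsilon_i$, it follows that
$$\delta'\le\mathbb E\Big[1_{\tau_k\ne0}\ \mathbb P_\epsilon\Big(P\big(\textstyle\sum_{i\in I}\epsilon_iw_i\big)=0\Big)\Big].\tag{8}$$

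We bound the inner probability by decoupling, as in [9]. Split $I$ into $k$ nearly equal blocks, with block sums $W_1,\dots,W_k$ and independent copies $W_l'$. By $k$ applications of Cauchy–Schwarz, the $2^k$-th power of the inner probability is at most the probability that $P$ vanishes at all $2^k$ sums formed by choosing $W_l$ or $W_l'$ for each $l$.

By (S2), the degree $k$ part of $P(u)$, for $u$ of order at most $k$, is $\pm\tau_ku_{k-1}^k$. So the alternating sum of these $2^k$ values is
$$\pm k!\,\tau_k\prod_{l=1}^k(W_l-W'_l)_{k-1}.$$
By the Erdős–Littlewood–Offord inequality, each factor vanishes with probability $O_k(M^{-1/2})$. The inequality holds over any field of characteristic zero: apply a $\mathbb Q$-linear functional that is nonzero on each coefficient. Thus the right side of (8) tends to $0$ as $M\to\infty$, a contradiction. ∎

## 4. Proof of Theorem 3

**Long runs of zero minors are unlikely.** Let $(a_i)$ be a random sequence in which each term, given the earlier ones, takes any one value with probability at most $q$. Put $D_r=\det(a_{i+j})_{i,j<r}$ and $D_0=1$, and define a linear functional by $\mathcal L(x^i)=a_i$.

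If $D_r\ne0$, then $a_0,\dots,a_{2r-1}$ determine a monic $Q$ of degree $r$ with $\mathcal L(x^iQ)=0$ for $i<r$. If this vanishing holds for all $i<r+l$, then in the basis $1,\dots,x^{r-1},Q,\dots,x^lQ$ we find
$$D_{r+l+1}=\pm D_r\,\mathcal L(x^{r+l}Q)^{l+1}.$$
So each further zero minor prescribes one further term of the sequence, and
$$\mathbb P(D_r\ne0,\ D_{r+1}=\dots=D_{r+l}=0)\le q^l.$$
Summing over the last nonzero minor before the run, any $L+1$ specified consecutive minors all vanish with probability at most
$$q^{L+1}/(1-q).\tag{9}$$

**The matrix $T_n$.** Take $H$ from (2), $F=\mathbb Q(d_0,d_1,\dots)$ and $e_j=d_jt^{-j-1}$. Put
$$P_n(B)=\det(H+B_{[n]}),\qquad I_n=\{f\in\mathcal R:f(P_n)=0\}.$$
Every subsequential limit of the laws of $(b,I_n)$ is a stationary measure on $\mathcal X$. It satisfies (4), by (9) applied to the $h_j$ in reverse order. The event $\tau_0=0$ is clopen, so Theorem 4 gives $\mathbb P(\det H=0)\to0$.

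**The matrix $T_n^{\rm sym}$.** Identify a vector $y$ with $y(w)=\sum y_iw^{i-(n-1)/2}$. Put $\mathcal L(w^j)=\xi_{|j|}$ and $x=w+w^{-1}$. The bilinear form of $T_n^{\rm sym}$ is $\mathcal L(y(w)y'(1/w))$.

The even and odd functions under $w\mapsto1/w$ are orthogonal for this form. For even $n$ they are the polynomials in $x$ multiplied by $w^{1/2}\pm w^{-1/2}$. For odd $n$ the multipliers are $1$ and $w-w^{-1}$. So $T_n^{\rm sym}$ is invertible exactly when two Hankel matrices are. Their entries are
$$h_i=\mathcal L\big(\pi(x)\,x^{n-1-\deg\pi-i}\big),\qquad 0\le i\le n-1-\deg\pi,$$
where $\pi=x\pm2$ for even $n$, and $\pi\in\{1,x^2-4\}$ for odd $n$.

The entry $h_i$ is a nonzero multiple of $\xi_{n-1-i}$ plus a combination of variables of smaller index. Use Section 2 to write $\xi_{n-1-j}=x_j+d_jb_j$. Then (9) applies again.

For fixed $j$ and large $n$, flipping $b_j$ adds or subtracts a Hankel matrix of order $j+1$. By the binomial theorem, its entries are $d_j$ times rational polynomials in $n$. Fix the parity of $n$ and the choice of $\pi$. Take $F=\mathbb Q(d_0,d_1,\dots)(\mathsf n)$ with $\mathsf n$ an indeterminate, and let $e_j$ be this matrix with $\mathsf n$ in place of $n$.

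Define $I_n$ by substituting $\mathsf n=n$. For each fixed $f$ this makes sense for large $n$. The limit argument above now applies unchanged. ∎

## 5. Nearly square matrices

In Sections 5 and 6 assume (2) and (3), fix $\varepsilon\in(0,1)$, and put $\eta=e^{-n^\varepsilon}$. Constants may depend on $\varepsilon,p,d,C_0$.

For $\beta\le\alpha$, let $H[\beta,\alpha]$ be the submatrix with rows $\beta,\dots,n-1$ and columns $\alpha,\dots,n-1$. Put
$$\sigma(\beta,\alpha)=\min_{\|y\|_\infty=1}\|H[\beta,\alpha]y\|_\infty,$$
and $\sigma(\beta,\alpha)=\infty$ if $\alpha\ge n$. For $\alpha<n$, the least singular value of $H[\beta,\alpha]$ is at least $\sigma(\beta,\alpha)/\sqrt n$.

The Hankel structure enters through one identity. If $y,y'$ are supported in $[r,n)$, then
$$\sum_iy_i(Hy')_{i-r}=\sum_{i,j}h_{i+j-r}\,y_iy_j'=\sum_jy'_j(Hy)_{j-r}.\tag{10}$$

**Proposition 8.** There is $k_*$ such that, for all large $n$, all $k\ge k_*$ and all $\beta\ge0$,
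$$\mathbb P\big(\sigma(\beta,\beta+k)\le\eta\big)\le2/k.$$

*Proof.* Put $\gamma=\varepsilon/10$, $\ell=\lceil k^{1+\gamma}\rceil$ and $\alpha=\beta+k$. We may assume $\alpha<n$. We show that for $\lambda\ge n^{\varepsilon/2}$,
$$\mathbb P\big(\sigma(\beta,\alpha)\le e^{-\lambda},\ \sigma(\beta,\alpha+\ell)>e^{-\lambda/20}\big)\le1/k.\tag{11}$$
This suffices. Start with $\lambda=n^\varepsilon$ and iterate $(k,\lambda)\mapsto(k+\ell,\lambda/20)$. After $O(\log\log n)$ steps no columns remain, while $\lambda$ still exceeds $n^{\varepsilon/2}$. The error probabilities sum to at most $2/k$.

*Step 1: concentrating a near-null vector.* On the event in (11), take a minimizing $y$ for $\sigma(\beta,\alpha)$. Put $Q(t)=\sum_j Q_jt^j$ with $Q_j=y_{\alpha+j}$.

Some $j<\ell$ has $|Q_j|>e^{-\lambda/10}$. Otherwise, deleting these coordinates would give $\sigma(\beta,\alpha+\ell)\le e^{-\lambda/20}$. With $\theta_*=\lambda/(10\ell)$, it follows that
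$$M(\theta):=\max_j|Q_j|e^{-\theta j}\ge e^{-\lambda/5}\qquad(0\le\theta\le\theta_*).$$
The least maximizing index $\nu(\theta)$ is nonincreasing in $\theta$, and it is at most $4\ell$ on $[\theta_*/2,\theta_*]$.

Put $s=\lfloor k/5\rfloor$ and split $[\theta_*/2,\theta_*]$ into $L=\lceil8\ell/s\rceil$ equal intervals. On one of them $\nu$ varies by at most $s/2$. Let $\theta$ be its midpoint, and write $\nu=\nu(\theta)$ and $M=M(\theta)$. Then
$$|Q_j|e^{-\theta j}\le Me^{-\kappa}\quad\text{for }|j-\nu|>s,\qquad\text{where }\kappa=\frac{\theta_*s}{8L}.\tag{12}$$
Indeed, let $\rho=\theta_*/(4L)$ be the half-length of the interval. For $j>\nu+s$, comparison with the maximal term at $\theta-\rho$ bounds the left side by $Me^{-\rho(j-\nu(\theta-\rho))}\le Me^{-\rho s/2}$. For $j<\nu-s$, use $\theta+\rho$.

The definitions give
$$cn^{3\gamma}\le\kappa\le\min(\lambda/2,\ \theta s),\qquad \kappa/\theta\ge ck^{1-\gamma}.\tag{13}$$

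Average $Q(e^{-\theta}\zeta)\zeta^{-\nu}$ over the $k$-th roots of unity $\zeta$. By (12), one of them has $|Q(e^{-\theta}\zeta)|\ge M/2$. Call $(\theta,\nu,\zeta)$ the *label* of the configuration of bits. There are at most $L(4\ell+1)k\le k^3$ labels.

*Step 2: comparing configurations with the same label.* Fix a label. Put $t_0=e^{-\theta}\zeta$ and $J=2\alpha+2\nu-2s$, so that $s\le J\le2n-2$. Suppose two configurations $h,h'$ have this label and agree at all indices greater than $J$. Define
$$g(t)=\sum_{l=0}^J(h-h')_{J-l}\,t^l.$$
Apply (10) to each configuration, for $0\le r\le k$, and subtract. This shows that the coefficients of $gQQ'$ in degrees
$$2\nu-2s,\ \dots,\ 2\nu-2s+k$$
have modulus at most $2ne^{-\lambda}$.

Since $5s\le k$, every term $g_lQ_iQ'_jt_0^{l+i+j}$ of any other degree has $|i-\nu|>s$, $|j-\nu|>s$ or $l>s$. By (12) and (13), its modulus is at most $n^{C_0}MM'e^{-\kappa}$. Also $MM'\ge e^{-2\lambda/5}$. Summing all terms and dividing by $|Q(t_0)Q'(t_0)|\ge MM'/4$ gives
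$$|g(t_0)|\le n^{C}e^{-\kappa}\le e^{-\kappa/2}.\tag{14}$$

*Step 3: anticoncentration.* Put $D=\lceil(C_0+1)\theta^{-1}\log n\rceil$. Consider the bits $b_{J-l}$ with $l$ a multiple of $D$ in $[0,\kappa/(4\theta)]$. By (13), their number is at least $c\min(\kappa/\theta,\kappa/\log n)\ge c'k^\gamma$.

Condition on all other bits. Two distinct assignments of the chosen bits give
$$|g(t_0)|\ge e^{-\kappa/4}(d-2/n),$$
by looking at the first nonzero term of $g$. This contradicts (14), so at most one assignment has the given label. The event in (11) therefore has probability at most $k^3q^{c'k^\gamma}\le1/k$. ∎

The next lemma is deterministic.

**Lemma 9.** Fix $\beta\ge0$ and $L\ge1$, and let $n$ be large. If $\sigma(\beta,\beta+L)>\eta$, then $\sigma(j,j)>\eta^{(10L)^L}$ for some $j\in[\beta,\beta+L]$.

*Proof.* Put $\delta_\alpha=\eta^{(10L)^{\beta+L-\alpha}}$. We may assume $\sigma(\beta,\beta)\le\delta_\beta$. Then for some $\alpha\in[\beta,\beta+L)$, with $\delta=\delta_{\alpha+1}$,
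$$\sigma(\beta,\alpha)\le\delta^{10L},\qquad\sigma(\beta,\alpha+1)>\delta.$$
A minimizer $y$ for $\sigma(\beta,\alpha)$ has $|y_\alpha|\ge\delta^2$. Otherwise deleting $y_\alpha$ would contradict the second inequality.

Suppose $\sigma(\alpha+1,\alpha+1)\le\delta^{10L}$, with minimizer $y'$, and put $z=Hy'$. Then $|z_i|\le\delta^{10L}$ for $i>\alpha$. For $0\le r\le\alpha-\beta$, identity (10) gives $|\sum_{i\ge\alpha}y_iz_{i-r}|\le n\delta^{10L}$. Hence
$$|z_{\alpha-r}|\le\delta^{-3}\max\Big(\delta^{10L},\ \max_{i>\alpha-r}|z_i|\Big).$$
By induction, $|z_i|\le\delta^{7L}$ for all $i\ge\beta$. This contradicts $\sigma(\beta,\alpha+1)>\delta$. So $j=\alpha+1$ works. ∎

## 6. Proof of Theorem 2

We repeat the limit argument of Section 4, with "very small" in place of "zero".

**Normalization.** Put $r=\lceil\log n\rceil$ and $Y=H[r,2r]$. Let $c_n$ be the product of the $n-2r$ singular values of $Y$, or $1$ if that product is zero. It does not depend on the first $r$ bits. By Proposition 8, $s_{\min}(Y)\ge\eta/n$ with probability tending to one.

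Let $X$ be a square submatrix of $H$ containing $Y$. With singular values in decreasing order, interlacing gives $s_i(X)\ge s_i(Y)\ge s_{i+3r}(X)$. On the event just described, therefore,
$$\min(1,s_{\min}(X))^{2r}\le\frac{|\det X|}{c_n}\le e^{n^{2\varepsilon}}s_{\min}(X).\tag{15}$$

Take $F=\mathbb Q(d_0,d_1,\dots)$, $e_j=d_jt^{-j-1}$ and
$$P_n(B)=\det(H+B_{[n]})/c_n.$$
For large $n$, each fixed coefficient of $P_n$ is $0$ or $\pm\det X/c_n$ for such an $X$. So every fixed $f\in\mathcal R$ satisfies $|f(P_n)|\le\exp(O_f(n^{2\varepsilon}))$ with probability tending to one.

**The limiting ideal.** Let $\vartheta$ be independent and uniform on $[3\varepsilon,4\varepsilon]$. Put $\Lambda=n^\vartheta$ and
$$I_n=\{f\in\mathcal R:|f(P_n)|\le e^{-\Lambda}\}.$$
Any given number lies in $[\Lambda/3,3\Lambda]$ with probability $O(1/\log n)$. So for each fixed $f$, with probability tending to one,
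$$|f(P_n)|\le e^{-3\Lambda}\qquad\text{or}\qquad e^{-\Lambda/3}\le|f(P_n)|\le e^{\Lambda}.$$

Let $m$ be a subsequential limit law of $(b,I_n)$. By this dichotomy, the limiting set is almost surely closed under addition and under multiplication by $\mathcal R$. Its complement contains $1$ and is closed under multiplication. So it is a prime ideal, and it contains all the identities defining states. Thus $m$ is a measure on $\mathcal X$. It is stationary because $c_n$ and $\Lambda$ do not depend on the first $r$ bits.

**Conclusion.** Fix $k\ge0$ and $L\ge k_*$. By Proposition 8, Lemma 9 and the lower bound in (15), with probability at least $1-2/L-o(1)$ some $j\in[k,k+L]$ has $|\tau_j(P_n)|\ge e^{-n^{2\varepsilon}}$. Hence
$$m(\tau_k=\dots=\tau_{k+L}=0)\le2/L.$$
Theorem 4 applies to every such $m$, so $\mathbb P(|\tau_0(P_n)|\le e^{-\Lambda})\to0$. The upper bound in (15) now gives $\mathbb P(s_{\min}(H)\le e^{-n^{5\varepsilon}})\to0$. Since $\varepsilon$ was arbitrary, Theorem 2 follows. ∎

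## 7. There are few small singular values

From now on $\mathbb E\xi=0$ and $\mathbb E|\xi|^2=1$. Let $\nu_{n,z}$ be the empirical singular value distribution of $T_n/\sqrt n-z$.

**Proposition 10.** For each $z\in\mathbb C$ there is $C$, depending on $z$ and the law of $\xi$, such that
$$\mathbb E\,\nu_{n,z}([0,\eta])\le C\eta^{1/3}\qquad\text{for all }\eta\ge n^{-1/5}.$$

*Proof.* We may assume $\eta$ is small. After reversing columns and relabelling, we work with the complex symmetric matrix
$$H=n^{-1/2}(\xi_{i+j})-zJ,$$
where $J$ is the reversal matrix. Fix a Fourier vector $u=n^{-1/2}(e^{\mathrm i j\theta})_{j<n}$ and put $\delta=\eta^{1/6}$. Let $\mathcal E_\eta$ be the set of matrices $Y$ that have a unit vector $w$ with
$$\|Yw\|\le\eta,\qquad|u^Tw|\ge\delta.$$
It suffices to prove, uniformly in $\theta$, that
$$\mathbb P(H\in\mathcal E_\eta)\le C\eta^{1/3}.\tag{16}$$
Indeed, let $\Pi$ project onto the right singular vectors with singular value at most $\eta$. Then $\mathbb E\|\Pi\bar u\|^2\le\delta^2+\mathbb P(H\in\mathcal E_\eta)$, and we sum over a Fourier basis.

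Choose a real function $\varphi$ with $|\varphi|\le1$, $\mathbb E\varphi(\xi)=0$ and $a:=\mathbb E\xi\varphi(\xi)\ne0$. The centered indicator of the half-plane in Section 2 will do. Put
$$\Delta_\zeta=a(\zeta uu^T+\bar\zeta\,\bar u\bar u^T).$$
Let $L=\lfloor|a|\delta^2/(80\eta)\rfloor$, and let $\zeta$ range over the grid $\{(j+\mathrm il)/(2L):1\le j,l\le L\}$.

*Step 1: for symmetric $Y$, at most $4L$ grid points satisfy $Y-\Delta_\zeta\in\mathcal E_{2\eta}$.* Call these points bad. For each, choose a witness $w$ and put $\rho_\zeta=\bar u^Tw/u^Tw$. For two bad points, symmetry gives $|w'^T(\Delta_\zeta-\Delta_{\zeta'})w|\le4\eta$. So
$$\big|(\zeta-\zeta')+\overline{(\zeta-\zeta')}\,\rho_\zeta\rho_{\zeta'}\big|\le\frac{4\eta}{|a|\delta^2}\le\frac1{20L}.$$
Thus $\rho_\zeta\rho_{\zeta'}$ is within $1/10$ of $-1$ for distinct bad points in one row, and within $1/10$ of $1$ for distinct bad points in one column.

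Now use $\rho_1^2=(\rho_1\rho_2)(\rho_1\rho_3)/(\rho_2\rho_3)$. A bad point in a row with at least three bad points has $\operatorname{Re}\rho^2<0$. A bad point in a column with at least three has $\operatorname{Re}\rho^2>0$. So each bad point lies in a row or a column with at most two bad points, which proves the claim.

*Step 2: imitating $\Delta_\zeta$ by resampling.* Put $t_j=\operatorname{Re}(\zeta e^{\mathrm ij\theta})$. Independently for each $j$, with probability $2n^{-1/2}$, replace $\xi_j$ by a fresh sample from the law of $\xi$ weighted by $1+t_j\varphi$. Call the resulting matrix $H^\zeta$.

The new entries have density $\prod_j(1+2n^{-1/2}t_j\varphi(\xi_j))$ with respect to the old ones. Its $L^2$ norm is at most $e^4$. Hence
$$\mathbb P(H^\zeta-\Delta_\zeta\in\mathcal E_{2\eta})\le e^4\,\mathbb P(H-\Delta_\zeta\in\mathcal E_{2\eta})^{1/2}.\tag{17}$$

Condition on the original entries, and suppose $H\in\mathcal E_\eta$ with witness $w$. The vector $(H^\zeta-\Delta_\zeta-H)w$ has conditional mean $-2n^{-1/2}(H+zJ)w$, of norm $O(n^{-1/2})$. The replacements are independent and each $0/1$ antidiagonal matrix has norm one. So the conditional variance is at most $Cn^{-3/2}\sum_j(1+|\xi_j|^2)$. Markov's inequality, averaged over the original entries, gives
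$$\mathbb P(H\in\mathcal E_\eta)\le\mathbb P(H^\zeta-\Delta_\zeta\in\mathcal E_{2\eta})+Cn^{-1/2}\eta^{-2}.$$

Average this over the grid, using (17), Jensen's inequality and Step 1:
$$\mathbb P(H\in\mathcal E_\eta)\le e^4(4/L)^{1/2}+Cn^{-1/2}\eta^{-2}.$$
Since $L\asymp\eta^{-2/3}$ and $\eta\ge n^{-1/5}$, this proves (16). ∎

## 8. Proof of Theorem 1

We use Girko's Hermitization lemma in the form [5, Lemma 4.3]. Suppose that for almost every $z$:

1. $\nu_{n,z}$ converges weakly in probability to a deterministic probability measure $\nu_z$;
2. $\log s$ is uniformly integrable in probability for $(\nu_{n,z})_n$.

Then the empirical eigenvalue distributions converge weakly in probability to a probability measure satisfying (1).

**Convergence of singular values.** This is the standard count of [7, 8, 11, 15]. We include it to show that the limit does not depend on $\xi$. Suppose first that $\xi$ is bounded, and put $X=T_n/\sqrt n$.

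Encode a word of length $l$ in $X,X^*$ by signs $\epsilon_r=\pm1$. Its normalized trace is $n^{-1-l/2}$ times a sum of products of variables $\xi_{j_r}$ or $\bar\xi_{j_r}$. The sum runs over closed walks in $[0,n)$ with steps $-\epsilon_rj_r$.

In the expectation, each index must occur at least twice, so only pairings can contribute in the limit. If a pair has equal signs, the constraint $\sum\epsilon_rj_r=0$ removes a degree of freedom. Each pairing of the $X$'s with the $X^*$'s contributes a Riemann sum converging to a volume in $[0,1]$ that does not depend on $\xi$.

The variance is $O(1/n)$. Indeed, two walks with nonzero covariance share an index, and every index occurs at least twice in their union. Either they use at most $l-1$ distinct indices, or they form a pairing for which the closing constraint is nontrivial.

So the even moments of $\nu_{n,z}$ converge in probability to universal limits, the $2k$-th being at most $(1+|z|)^{2k}k!$. By Carleman's criterion these determine a measure $\nu_z$ on $[0,\infty)$, and condition 1 follows.

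For general $\xi$, approximate it in $L^2$ by a bounded, centered $\xi'$ of variance one. By Mirsky's inequality, the expected squared $2$-Wasserstein distance between the two singular value distributions is at most $\mathbb E|\xi-\xi'|^2$. So condition 1 holds with the same $\nu_z$.

**Uniform integrability.** At infinity this follows from $\mathbb E\int s^2d\nu_{n,z}=1+|z|^2$.

Near zero, apply Theorem 2 with $M_n=-z\sqrt n\,I$. With probability tending to one, $s_{\min}(X-z)\ge e^{-n^{1/20}}$. On this event, for fixed $\eta<1/2$ and large $n$,
$$\int_0^\eta|\log s|\,d\nu_{n,z}\le n^{1/20}\nu_{n,z}([0,n^{-1/5}])+\int_{n^{-1/5}}^\eta|\log s|\,d\nu_{n,z}.$$
By Proposition 10, the right side has expectation at most
$$Cn^{1/20-1/15}+C\eta^{1/3}|\log\eta|.$$
This tends to zero as $n\to\infty$ and then $\eta\to0$. Finitely many values of $n$ do not matter, since for almost every $z$ each $X-z$ is almost surely invertible. Condition 2 follows, and with it convergence to a universal $\mu_T$ satisfying (1).

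**Properties of the limit.** Replacing $\xi$ by $e^{\mathrm i\alpha}\xi$ rotates the spectrum and leaves the limit unchanged. So $\mu_T$ is rotation invariant. Weyl's inequality between eigenvalues and singular values, applied with bounded $\xi$, gives
$$\int|w|^{2k}d\mu_T\le\int s^{2k}d\nu_0\le k!.$$

Finally, let $\xi$ be a standard complex Gaussian. Taking half-sums and half-differences of $\xi_j$ and $\xi_{j-n}$, and splitting $\xi_0$ into two independent halves, we write $X=C+S$. Here $C$ is circulant, $S$ is skew-circulant, and the two are independent. Each eigenvalue of $C$ has the law of a complex Gaussian $g$ of variance $1/2$.

The function $\zeta\mapsto\log|\det(C+\zeta S-z)|$ is subharmonic, and $e^{\mathrm i\alpha}S$ has the law of $S$. Therefore
$$\mathbb E\int\log s\,d\nu_{n,z}\ge\mathbb E\log|g-z|=\mathbb E\log\max(|g|,|z|).$$
Bound $\log s$ above by $\frac12\log(s^2+\eta)$, let $n\to\infty$, and then let $\eta\to0$. By (1), for almost every $z$,
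$$\int\log|w-z|\,d\mu_T(w)\ge\mathbb E\log\max(|g|,|z|)>\log|z|.$$
A rotation invariant probability measure supported in a disc would give exactly $\log|z|$ outside that disc. So $\mu_T$ has unbounded support. ∎
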